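\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\f}{\frac}
\newcommand{\e}{\varepsilon}
\newcommand{\ini}{{\rm in}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ifD}{\langle \tfrac1{D_x}\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[The sharp threshold for the Couette flow in the plane]{The sharp stability threshold of the two-dimensional Couette flow in the whole plane}
\author{Claude}
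\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the threshold exponent for enhanced dissipation and inviscid damping near the Couette flow in $\R^2$ equals $\f13$. Both effects hold for vorticity perturbations of size $\e_0\nu^{\f13}$ in $W^{3,1}(\R^2)$, which answers a question of Li, Liu and Zhao. Conversely, at every Sobolev regularity there are perturbations of size $\nu^{\f13}|\log\nu|^C$ for which a nonlinear chain of echoes destroys the enhanced dissipation estimate. The same construction shows that in $H^m(\R^2)$, without control of the low horizontal frequencies, the exponent is at least $\f12$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations in $\R^2$ with viscosity $0<\nu\le1$, near the Couette flow. If the velocity is written as $(y,0)+u$, then $\omega=\p_yu^1-\p_xu^2$ solves
\begin{equation}\label{NS}
\left\{\begin{array}{l}
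\p_t\omega+y\p_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad (t,x,y)\in\R^+\times\R^2,\\
u=(\p_y,-\p_x)\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_\ini .
\end{array}\right.
\end{equation}

\subsection{Backgrounds}
For the linearization of \eqref{NS}, Kelvin's explicit solution shows that the horizontal frequency $k$ is damped by the factor $e^{-\nu k^2t^3/12}$ (enhanced dissipation), and that the velocity decays even when $\nu=0$ (inviscid damping). The threshold problem, in the form given in \cite{BGM}, asks how small the data must be in terms of $\nu$ for these effects to survive the nonlinearity. On $\mathbb T\times\R$, the answer depends on the regularity:
\begin{itemize}
\item in Gevrey classes of index less than $2$, the size may be independent of $\nu$ \cite{BM,BMV};
\item in Sobolev spaces of high enough order, the size $\nu^{\f13}$ is sufficient \cite{MZ,WZ};
\item at regularity close to $L^2$, the exponent $\f12$ cannot be improved \cite{LMZ}.
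\end{itemize}

On $\R^2$, both effects degenerate as $k\to0$. Following Li, Liu and Zhao \cite{LLZ}, we call $\beta$ \emph{admissible} for a space $X$ if there are $c,C,\e_0>0$ such that, for all small $\nu$, the condition $\|\omega_\ini\|_X\le\e_0\nu^\beta$ implies
\begin{equation}\label{question}
\big\|e^{c\nu^{\f13}|D_x|^{\f23}t}\omega\big\|_{L^\infty(\R^+;L^2)}
+\big\|e^{c\nu^{\f13}|D_x|^{\f23}t}\p_xu\big\|_{L^2(\R^+;L^2)}\le C\|\omega_\ini\|_X .
\end{equation}
Arbon and Bedrossian \cite{AB} obtained stability in the plane at size $\nu^{\f12}$, up to a logarithm and with a slower rate at very low frequencies. In \cite{LLZ}, it is shown that $\f12$ is admissible for the norm $\|\jb{D_x}^m\ifD^\sigma\cdot\|_{L^2}$ when $m>\f12$ and $0<\sigma<\f12$. The main theorem there assumes, for some $\delta>0$, that
\begin{equation}\label{LLZ}
\|\jb D^6\ifD^4\omega_\ini\|_{L^2}+\|\jb D^5\ifD^4\omega_\ini\|_{L^1}\le\nu^{\f13+\delta},
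\end{equation}
and gives \eqref{question} with $|k|^{\f23}$ replaced by $\lambda(k)=\min(1,|k|^{\f23})$. The authors ask \cite[Remark 1.3]{LLZ} whether $\f13$ is admissible for $H^m\cap W^{m,1}\cap\dot H^{-1}$ when $m$ is large.

In the channel $\R\times[-1,1]$ with Navier-slip conditions, Chen, Li and Miao \cite{CLM} reached the size $\nu^{\f13}$ in $H^3\cap L^1_xH^3_y$, with an algebraic weight in place of the exponential one. In the opposite direction, Guo and Luo \cite{GL} proved that for the Euler equations in $\R^2$, localized perturbations of one sign are not damped, however small and smooth they are. This rules out a size independent of $\nu$. We know of no earlier positive lower bound on $\beta$ for spaces of high regularity.

\subsection{Main results}
Let $S_j=(j-1,j+1)\times\R$ and $\|\omega\|_{\cX}=\sum_{j\in\Z}\|\omega\|_{H^2(S_j)}$. The embedding $W^{1,1}(S_j)\subset L^2(S_j)$ and the Cauchy--Schwarz inequality give
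\[
\|\omega\|_\cX\lesssim\|\omega\|_{W^{3,1}},\qquad \|\omega\|_\cX\lesssim_s\|\jb x^s\omega\|_{H^2}\quad(s>\tfrac12).
\]

\begin{thm}\label{thm1}
There is $\e_0>0$ such that, if $0<\nu\le1$ and $\e:=\|\omega_\ini\|_\cX\le\e_0\nu^{\f13}$, then \eqref{NS} has a unique global solution. For every $c>0$ and $0\le\sigma<\f12$, there is $C=C(c,\sigma)$ such that, for all $t\ge0$, we have
\begin{itemize}
\item[(1)] enhanced dissipation:
\begin{equation}\label{ED}
\big\|e^{c\nu^{\f13}|D_x|^{\f23}t}\jb{D_x}^2\ifD^\sigma\omega(t)\big\|_{L^2}\le C\e;
\end{equation}
\item[(2)] inviscid damping:
\begin{equation}\label{ID}
\big\|e^{c\nu^{\f13}|D_x|^{\f23}t}\jb{D_x}\ifD^\sigma\p_xu(t)\big\|_{L^2}\le C\e\jb t^{\sigma-1}.
\end{equation}
\end{itemize}
\end{thm}

The exponent $\f13$ cannot be lowered, even for the weaker rate $\lambda$.

\begin{thm}\label{thm2}
For $m\ge0$, there is $C_m$ such that the following holds for all sufficiently small $\nu$. There are real Schwartz data $\omega_\ini$ with
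\begin{equation}\label{dataA}
\|\jb D^m\ifD^m\omega_\ini\|_{L^1\cap L^2}\le\nu^{\f13}|\log\nu|^{C_m},
\end{equation}
and a time $t_*>0$, such that the solution of \eqref{NS} satisfies
\begin{equation}\label{failure}
\big\|e^{c\nu^{\f13}\lambda(D_x)t_*}\omega(t_*)\big\|_{L^2}\ge\nu\, e^{\f c4|\log\nu|^2}\qquad\text{for every }c>0 .
\end{equation}
For each $0\le\sigma<\f16$, the same is true with \eqref{dataA} replaced by
\begin{equation}\label{dataB}
\|\jb D^m\ifD^\sigma\omega_\ini\|_{L^2}\le\nu^{\f12-\sigma}|\log\nu|^{C_m}.
\end{equation}
\end{thm}

The right side of \eqref{ID} is square integrable in time, and the right side of \eqref{failure} tends to infinity as $\nu\to0$. Hence the threshold is determined.

\begin{col}
Let $m\ge3$ be an integer. Let $X$ be $W^{m,1}$, or $H^m\cap W^{m,1}\cap\dot H^{-1}$, or the space defined by the norm in \eqref{LLZ}. Then $\beta$ is admissible for $X$ if and only if $\beta\ge\f13$.
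\end{col}

\begin{rmk}
The norm in \eqref{LLZ} controls the $W^{3,1}$ norm, so Theorem \ref{thm1} contains the main theorem of \cite{LLZ}. It removes the loss $\nu^\delta$ and the condition that $\hat\omega_\ini$ vanish at $k=0$. It also gives the full rate $|k|^{\f23}$, and inviscid damping at each time.
\end{rmk}

\begin{rmk}
By \eqref{dataB}, no $\beta<\f12$ is admissible for $H^m$, whatever $m$ is. Thus some low-frequency condition is necessary at size $\nu^{\f13}$, as was predicted from a toy model in \cite{LLZ}. Moreover, the exponent $\f12$ obtained there is sharp in the limit $\sigma\to0$.
\end{rmk}

\begin{rmk}
Theorem \ref{thm2} is not due to an exponentially small tail. By Proposition \ref{prop:main}, the component responsible for \eqref{failure} has the size of the data, up to a power of $|\log\nu|$. Instability here means the failure of \eqref{question}; we make no claim about the later dynamics. We do not determine the exact power of $|\log\nu|$ at which \eqref{question} first fails, nor the exact threshold for the norm in \eqref{dataB} when $\sigma>0$.
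\end{rmk}

\subsection{Challenges and ideas}
In coordinates moving with the shear, the nonlinearity contains the kernel $\eta/(l^2+(\eta-lt)^2)$. It is large near the critical time $t=\eta/l$, but its integral in $l$ equals $\pm\pi$ at every time. So if the Fourier transform of the solution is \emph{bounded} in the horizontal frequency, the resonances only produce growth at the rate $\e$. We propagate this bound until $t=\nu^{-\f13}$ by cutting the data into strips. After that time, the velocity is essentially $O(\e/t)$. Its norm in $L^2_t$ is then $O(\e\nu^{\f16})$, which is small compared with $\nu^{\f12}$, and a fixed point argument applies.

Bounds on the Fourier transform play a related role for the unconfined Vlasov equation in \cite{BMM}, and an $L^1_x$ hypothesis is used in \cite{CLM}. A splitting into two time scales appears in \cite{WZ,LLZ}. Our analytic weight adapts the device of Foias and Temam \cite{FT} to the shear. Pointwise Fourier majorants are used for the Navier--Stokes equations in \cite{LS}.

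For Theorem \ref{thm2}, we superpose a wave packet of amplitude about $b$ at frequency $(\pm1,0)$ and a very small one at frequency $(k_1,\xi_0)$. At time $\xi_0/j$, the mode $j$ excites the mode $j-1$ with gain about $b\xi_0/j^2$. This is the echo chain identified in \cite{BM}. It was used to prove instability for Euler in \cite{DM,DZ}, and its Vlasov counterpart is studied in \cite{B}.

Along the chain, the active mode has physical vertical frequency $O(t)$ instead of $jt$, and so it escapes enhanced dissipation. The difficulty is that the total gain exceeds every power of $1/\nu$, so a Gronwall estimate cannot control the errors. We construct a submultiplicative majorant, modelled on the weight of \cite{BM}, which matches the chain up to powers of $|\log\nu|$. The resonant interaction is a positive operator, and this yields the lower bound.

\subsection{Outline of the paper and Notations}
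Section \ref{s2} contains the estimates of the kernel and of the linear evolution. Theorem \ref{thm1} is proved in Section \ref{s3}, and Theorem \ref{thm2} in Section \ref{s4}.

\noindent{\bf Notations:} We write $p=(k,\xi)$ and $q=(l,\eta)$ for frequencies, $\jb a=(1+|a|^2)^{\f12}$, $D=(D_x,D_y)$ and $\log_+=\max(\log,0)$. The Fourier transform is normalized by $\widehat{fg}=\hat f*\hat g$. In a mixed norm such as $L^2_\xi L^\infty_k$, the norm in $k$ is taken first. The notation $a\lesssim b$ means $a\le Cb$, with $C$ independent of $\nu$ and $t$.

\section{Linear estimates}\label{s2}

Let $f(t,z,y)=\omega(t,z+ty,y)$ and $F=\hat f$. With $\nabla_L=(\p_z,\p_y-t\p_z)$ and $\Delta_L=\nabla_L\cdot\nabla_L$, equation \eqref{NS} becomes
\begin{equation}\label{profile}
\p_tf+U\cdot\nabla f=\nu\Delta_Lf,\qquad U=(\p_y,-\p_z)\Delta_L^{-1}f .
\end{equation}
For $0<\rho\le1$, define
\[
d_t(q)=\rho^2l^2+(\eta-lt)^2,\qquad
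B_t(G,H)(p)=\int_{\R^2}\f{\rho(l\xi-\eta k)}{d_t(q)}\,G(q)H(p-q)\,dq .
\]
We take $\rho=1$ everywhere, except in Lemma \ref{lem:kernel} and Section \ref{s4}. Then \eqref{profile} reads
\begin{equation}\label{Fourier}
\p_tF+\nu d_tF=B_t(F,F).
\end{equation}

By a solution we mean a solution of the Duhamel form of \eqref{Fourier} which is locally bounded in time with values in $\mathcal A=L^1\cap L^2_\xi L^\infty_k$. Such solutions are unique. Indeed,
\begin{equation}\label{basic}
|l\xi-\eta k|\le d_t(p)^{\f12}d_t(q)^{\f12},\qquad |q|\le2\jb td_t(q)^{\f12},\qquad \||q|^{-1}G\|_{L^1}\lesssim\|G\|_{\mathcal A}.
\end{equation}
On bounded time intervals, the Duhamel integrand is therefore at most $C_\nu(t-s)^{-\f12}\|G\|_{\mathcal A}\|H\|_{\mathcal A}$ in $\mathcal A$, and Gronwall's lemma applies.

Set
\[
L(\eta)=\log\Big(e+\f1{|\eta|}\Big),\qquad
\fm(k,l)=\f{\jb k^2}{\jb l^2\jb{k-l}^2}\lesssim\jb l^{-2}+\jb{k-l}^{-2}.
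\]

\begin{lem}\label{lem:kernel}
Let $0<\rho\le1$ and $\eta\ne0$. For all $t\ge0$,
\begin{equation}\label{k1}
\int_\R\f{\rho|\eta|}{d_t(q)}\,dl=\pi .
\end{equation}
For $t\ge1$, uniformly in $\rho$ and $k$,
\begin{equation}\label{k2}
\int_\R\f{\rho\,\fm(k,l)}{d_t(q)^{\f12}}\,dl\lesssim\f{\log(2+t)}tL(\eta),\qquad
\int_\R\f{\rho|l|\,\fm(k,l)}{d_t(q)}\,dl\lesssim\f{L(\eta)}t .
\end{equation}
\end{lem}

\begin{proof}
With $l_*=t\eta/(\rho^2+t^2)$, we have
\[
d_t(q)=(\rho^2+t^2)(l-l_*)^2+\f{\rho^2\eta^2}{\rho^2+t^2},
\]
which gives \eqref{k1}. For $t\ge1$, it also gives $d_t^{1/2}\gtrsim t|l-l_*|+\rho|\eta|/t$. In the first integral of \eqref{k2}, the region $|l-l_*|\ge1$ contributes $O(1/t)$. The remaining region contributes
\[
O\Big(\f\rho t\log\Big(1+\f{t^2}{\rho|\eta|}\Big)\Big),
\]
and $\rho\log(1/\rho)\le1$. The second bound follows from the first, \eqref{k1}, and $t|l|\le|\eta|+d_t^{1/2}$.
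\end{proof}

The linear evolution from time $s$ to time $t$ is multiplication by $e^{-(Q_t-Q_s)}$, where $Q_t(p)=\nu\int_0^td_s(p)\,ds$. Put
\[
\Psi_t=(1+Q_t)^{\f12},\qquad |p|_t^2=\jb t^2k^2+\xi^2 .
\]

\begin{lem}
For $0\le s\le t$,
\begin{gather}
\nu t|p|_t^2\lesssim Q_t(p)\lesssim\nu t|p|_t^2,\qquad Q_t-Q_s\ge\nu k^2\Big((t-s)+\f{(t-s)^3}{12}\Big),\label{Q}\\
|\Psi_t(p)-\Psi_t(p-q)|\le Q_t(q)^{\f12}\le\Psi_t(q),\qquad0\le\p_t\Psi_t\le\f\nu2d_t .\label{Psi}
\end{gather}
\end{lem}

\begin{proof}
Integration gives
\[
Q_t-Q_s=\nu(t-s)\Big(k^2+\Big(\xi-\f{k(t+s)}2\Big)^2+\f{k^2(t-s)^2}{12}\Big),
\]
which proves \eqref{Q}. For \eqref{Psi}, note that $Q_t^{1/2}$ is a seminorm and that $\p_t\Psi_t=\nu d_t/(2\Psi_t)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}

In this section, $T_0=\nu^{-\f13}$ and $\|G\|_Z=\|G\|_{L^2}+\|G\|_{L^2_\xi L^\infty_k}$. The hypothesis is $\e T_0\le\e_0$.

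\subsection{Estimates in the short time scale $t\le\nu^{-\f13}$}

\begin{prop}\label{prop:short}
If $\e_0$ is small enough, then the solution exists on $[0,T_0]$, and on this interval $\|\jb p^2e^{\Psi_t/2}F(t)\|_Z\lesssim\e$.
\end{prop}

\begin{proof}
Let $M$ be a constant to be chosen, and assume $M\e_0\le\f12$. On $[0,T_0]$, define
\[
\mu(t)=1-M\e\int_0^t\f{ds}{\jb s}\in[\tfrac12,1],\qquad A=\jb p^2e^{\mu\Psi_t},\qquad\cN(t)=\|AF(t)\|_Z .
\]
We also write $A$ for the Fourier multiplier, and $\tilde G=e^{\mu\Psi_t}|G|$. All implicit constants below are independent of $M$.

\emph{Step 1: the velocity.} We have
\[
|q|^2\le|q|_t^2\le2d_t+3\eta^2,\qquad |q|^3\lesssim|\eta|\jb q^2+|l|d_t .
\]
By \eqref{k1} and the Cauchy--Schwarz inequality,
\begin{equation}\label{vel}
\begin{aligned}
\Big\|\f{|\eta|+|q|_t^2}{d_t}\tilde F\Big\|_{L^1}&\lesssim\|\jb\eta\tilde F\|_{L^1_\eta L^\infty_l}+\|\tilde F\|_{L^1}\lesssim\cN,\\
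\Big\|\f{|\eta|\jb q^2+|q|^3}{d_t}\tilde F\Big\|_{L^2_\eta L^1_l}&\lesssim\|\jb q^2\tilde F\|_{L^2_\eta L^\infty_l}+\|l\tilde F\|_{L^2_\eta L^1_l}\lesssim\cN .
\end{aligned}
\end{equation}
These bounds will be combined with $\|G*H\|_{L^2}\le\|G\|_{L^1}\|H\|_{L^2}$ and
\begin{equation}\label{Young}
\|G*H\|_{L^2}\le\|G\|_{L^2_\eta L^1_l}\|H\|_{L^1_\xi L^2_k}\lesssim\|G\|_{L^2_\eta L^1_l}\|\jb pH\|_{L^2}.
\end{equation}
Since $|\hat U^1|=|\eta||F|/d_t$ and $\jb p^2\lesssim\jb q^2+\jb{p-q}^2$, we obtain from \eqref{Psi} that
\begin{equation}\label{product}
\|A(U^1h)\|_{L^2}\lesssim\cN\|Ah\|_{L^2}.
\end{equation}

\emph{Step 2: the commutator.} By \eqref{Psi},
\[
|A(p)-A(p-q)|\le\big(|q|^2+2|q||p-q|+\jb{p-q}^2Q_t(q)^{\f12}\big)e^{\mu\Psi_t(q)}e^{\mu\Psi_t(p-q)} .
\]
For the first two terms in the parentheses, we use $|l\xi-\eta k|\le|q||p-q|$. For the third, we use
\[
|l\xi-\eta k|\le\jb t^{-1}|q|_t\min(|p|_t,|p-q|_t),
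\]
which together with \eqref{Q} gives
\[
Q_t(q)^{\f12}|l\xi-\eta k|\lesssim\jb t^{-1}|q|_t^2\,\Psi_t(p)^{\f12}\Psi_t(p-q)^{\f12}.
\]
As $U$ is divergence free, $\mathrm{Re}(U\cdot\nabla Ah\,|\,Ah)=0$. Hence \eqref{vel} and \eqref{Young} imply
\[
|\mathrm{Re}(A(U\cdot\nabla h)\,|\,Ah)|\le C_1\cN\big(\|Ah\|_{L^2}^2+\jb t^{-1}\|\Psi_t^{\f12}Ah\|_{L^2}^2\big).
\]
On the other hand, $\p_tA\le(\f\nu2d_t-M\e\jb t^{-1}\Psi_t)A$. Therefore, as long as
\begin{equation}\label{boot}
C_1\cN\le M\e,
\end{equation}
a solution of $\p_th+U\cdot\nabla h-\nu\Delta_Lh=r$ satisfies
\begin{equation}\label{energy}
\f12\f d{dt}\|Ah\|_{L^2}^2+\f\nu2\|\nabla_LAh\|_{L^2}^2\le C_1\cN\|Ah\|_{L^2}^2+\|Ar\|_{L^2}\|Ah\|_{L^2}.
\end{equation}

\emph{Step 3: decomposition into strips.} Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(z-j)=1$. Write $f=\sum_jf_j$, where
\[
\p_tf_j+U\cdot\nabla f_j=\nu\Delta_Lf_j,\qquad f_j(0)=\chi(z-j)\omega_\ini .
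\]
The function $g_j=(z-j)f_j$ solves the same equation with the source
\[
r_j=U^1f_j-2\nu\big(\p_z-t(\p_y-t\p_z)\big)f_j .
\]
Let $E_j^2=\|Af_j\|_{L^2}^2+\|Ag_j\|_{L^2}^2$, so that $\sum_jE_j(0)\lesssim\e$. For $t\le T_0$, we have $|\p_k\Psi_t|\le Q_t(1,0)^{1/2}\le2$, and so $|\p_kA|\lesssim A$. Applying the Sobolev inequality in $k$ to $Ae^{ijk}\hat f_j$, we get
\begin{equation}\label{NE}
\cN\lesssim\sum_jE_j .
\end{equation}

These quantities are finite and continuous for a short time. Indeed, $U\cdot\nabla h=\nabla_L\cdot(vh)$ with $|\hat v|\le d_t^{-1/2}|F|$, and \eqref{basic} and \eqref{Young} give $\|A(vh)\|_{L^2}\lesssim\jb t\cN\|Ah\|_{L^2}$. The weight $A$ uses only half of the dissipation, and the other half absorbs $\nabla_L$. Picard iteration for the system $(f_j,g_j)_j$ thus converges in the norm
\[
\sum_j\big(\sup_tE_j+\|\nabla_LA(f_j,g_j)\|_{L^2_tL^2}\big),
\]
on an interval whose length depends only on $\nu$ and $\sum_jE_j$. The solution continues within $[0,T_0]$ while this sum stays bounded.

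Now assume \eqref{boot}, and apply \eqref{energy} to $f_j$ and $g_j$. By \eqref{product},
\[
\|Ar_j\|_{L^2}\|Ag_j\|_{L^2}\le C\cN E_j^2+\f\nu2\|\nabla_LAf_j\|_{L^2}^2+2\nu\jb t^2E_j^2 .
\]
It follows that $\f12\f d{dt}E_j^2\le(C\cN+2\nu\jb t^2)E_j^2$. The integral of the coefficient over $[0,T_0]$ is at most $CM\e_0+3$. If $CM\e_0\le1$, then $E_j(t)\le e^4E_j(0)$, and \eqref{NE} gives $\cN\le C_2\e$ with $C_2$ independent of $M$. We choose $M=2C_1C_2$, and then $\e_0$ small. This improves \eqref{boot} and finishes the proof.
\end{proof}

\subsection{Estimates in the long time scale $t\ge\nu^{-\f13}$}
For a function $G(t,p)$ on $[T_0,\infty)\times\R^2$, put
\[
G^*(\xi)=\sup_{t\ge T_0,\ k\in\R}\jb k^2e^{\Psi_t(p)/4}|G(t,p)|,\qquad\|G\|_*=\|\jb\xi^2G^*\|_{L^2}.
\]

\begin{prop}\label{prop:long}
We have
\[
\Big\|\int_{T_0}^te^{-(Q_t-Q_s)}B_s(G,H)\,ds\Big\|_*\lesssim\nu^{-\f13}\|G\|_*\|H\|_* .
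\]
\end{prop}

\begin{proof}
Write $l\xi-\eta k=l(\xi-ks)-k(\eta-ls)$. By \eqref{k2} and \eqref{Psi},
\[
\jb k^2e^{\Psi_s(p)/4}|B_s(G,H)(p)|\lesssim\f{|\xi-ks|+|k|\log(2+s)}s\,\big((LG^*)*H^*\big)(\xi).
\]
By \eqref{Psi} again, $e^{(\Psi_t-\Psi_s)/4}e^{-(Q_t-Q_s)}\le e^{-(Q_t-Q_s)/2}$. Since $\p_sQ_s=\nu d_s\ge\nu|\xi-ks|^2$, the Cauchy--Schwarz inequality yields
\[
\int_{T_0}^te^{-(Q_t-Q_s)/2}\f{|\xi-ks|}s\,ds\le(\nu T_0)^{-\f12}=\nu^{-\f13}.
\]
For $s\ge T_0$, we have $s^{-1}\log(2+s)\lesssim\nu^{\f16}$. Also, \eqref{Q} gives $Q_t-Q_s\ge\f12\nu k^2(t-s)^2$. Thus
\[
\int_{T_0}^te^{-(Q_t-Q_s)/2}\f{|k|\log(2+s)}s\,ds\lesssim\nu^{\f16}\int_0^\infty|k|e^{-\nu k^2\tau^2/4}\,d\tau\lesssim\nu^{-\f13}.
\]
Finally, $L$ is bounded for $|\eta|\ge1$ and square integrable on $[-1,1]$. Young's inequality then gives $\|\jb\xi^2((LG^*)*H^*)\|_{L^2}\lesssim\|G\|_*\|H\|_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
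For $t\ge T_0$, \eqref{Q} shows that $\Psi_t\ge|k|/\sqrt{12}$, and so $\jb k^2\lesssim e^{\Psi_t/8}$. Proposition \ref{prop:short} and \eqref{Psi} imply
\[
\|e^{-(Q_t-Q_{T_0})}F(T_0)\|_*\lesssim\e .
\]
Since $\e\nu^{-\f13}\le\e_0$, Proposition \ref{prop:long} and the contraction principle extend the solution to $[T_0,\infty)$, with $\|F\|_*\lesssim\e$. Combining the two time scales, we arrive at
\begin{equation}\label{global}
\sup_{t\ge0}\|W(t)\|_Z\lesssim\e,\qquad W:=\jb p^2e^{\Psi_t/8}|F| .
\end{equation}

As $\Psi_t\ge(\nu k^2t^3/12)^{1/2}$, we have $e^{c\nu^{1/3}|k|^{2/3}t}\le C_ce^{\Psi_t/8}$ for every $c>0$. Since $|k|^{-\sigma}\in L^2(-1,1)$, the bound \eqref{ED} follows from \eqref{global}.

The symbol of $\omega\mapsto\p_xu$ has modulus $|k|d_t^{-1/2}$ in the moving coordinates. If $t\le1$ or $|k|t\ge2|\xi|$, this is $O(\jb t^{-1})$, and \eqref{ED} applies. If $t\ge1$, then \eqref{k1} gives
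\[
\int_{|k|t\le2|\xi|}\f{|k|^{2-2\sigma}\jb k^{2+2\sigma}}{d_t\jb p^4}W^2\,dk
\lesssim\Big(\f{|\xi|}t\Big)^{2-2\sigma}\f{\jb\xi^{2\sigma-2}}{|\xi|}\sup_kW^2
\le t^{2\sigma-2}\sup_kW^2 .
\]
Integration in $\xi$ proves \eqref{ID}.\qed

\section{Proof of Theorem \ref{thm2}}\label{s4}

Both parts of the theorem will follow from the next statement.

\begin{prop}\label{prop:main}
There is an absolute constant $N_0$ with the following property. Let $0<\rho\le1$ and $n=(\rho/\nu)^{\f13}$, and let $N\ge N_0$ be an integer with $\log n\le N\le n^{1/100}$. Then there are real data with $\hat\omega_\ini\in C_c^\infty(\{k\ne0\})$, and a time $t_*$, such that the solution exists on $[0,t_*]$ and
\begin{gather}
\|\jb D^m\ifD^\sigma\omega_\ini\|_{L^r}\le C_{m,\sigma}N^{C_m}\rho^{\f23-\f1r-\sigma}\nu^{\f13}\qquad(m,\sigma\ge0,\ r=1,2),\label{size}\\
\big\|\mathbf 1_{[\f12\rho N^2,\,2\rho N^2]}(|D_x|)\,\omega(t_*)\big\|_{L^2}\ge N^{-66}\rho^{\f16}\nu^{\f13},\qquad
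\nu^{\f13}(\rho N^2)^{\f23}t_*\ge\tfrac12N^{\f13}.\label{survive}
\end{gather}
\end{prop}

Unless a dependence is displayed, the constants in this section are absolute, and $N_0$ is large compared with them.

\subsection{Decomposition}
We fix the parameters
\begin{gather*}
k_1=N^3,\quad k_2=N^2,\quad\xi_0=Nn,\quad b=\f{N^5}n,\quad t_0=N^{50},\quad T=\f{\xi_0}{k_2-\f12},\\
\theta=N^{-3},\qquad\delta=N^{-5},\qquad\Gamma=N^{10},\qquad\alpha=\f{N^{-50}}n .
\end{gather*}
They satisfy
\begin{equation}\label{par}
b\xi_0=k_1^2,\qquad T\le\f{2n}N,\qquad\log T\le N,\qquad n^{-3}T^3\le8\theta,\qquad n^{-3}\xi_0^3=k_1 .
\end{equation}
Denote the original time by $t'$, and set
\begin{equation}\label{ansatz}
\omega(t',x,y)=\rho f(t,\rho x-ty,y),\qquad t=t_0+\rho t'.
\end{equation}
With $d_t$ and $B_t$ now depending on $\rho$, equation \eqref{NS} for $F=\hat f$ becomes
\[
\p_tF+n^{-3}d_tF=B_t(F,F),\qquad t\in[t_0,T].
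\]
Let $S(t,s,p)=\exp(-n^{-3}\int_s^td_\tau(p)\,d\tau)$.

Take even smooth functions $\varphi\ge0$ and $0\le\psi\le1$, supported in $[-1,1]$ and $[-2,2]$ respectively, with $\int\varphi=1$ and $\psi=1$ on $[-1,1]$. The initial value is $F(t_0)=P_0+G_0$, where
\[
P_0=\f{(1-\theta)b}{\pi\delta}\,\varphi(\xi)\sum_\pm\varphi\Big(\f{k\pm1}\delta\Big),\qquad
G_0=\gamma\sum_\pm\psi(k\pm k_1)\,\psi\Big(\f{\xi\pm\xi_0}{k_1}\Big),
\]
and
\[
\gamma=\alpha N^{-10}e^{-\Lambda_0},\qquad\Lambda_0=\int_{k_2-\f12}^{k_1}\log\f{k_1^2}{l^2}\,dl\ge\f{N^3}2 .
\]
Each of the two bumps of $P_0$ has integral $(1-\theta)b/\pi$. The function $F(t_0)$ is real and even, so $\omega_\ini$ is real.

Put $P=S(t,t_0,p)P_0$ and $G^{\rm L}=S(t,t_0,p)G_0$, and write $F=P+G$. The resonant set is
\[
\cR=\{(t,p):\ t_0\le t\le T,\ |\xi-kt|\le\delta t\}.
\]
Using $l\xi-\eta k=\eta(l-k)+l(\xi-\eta)$, we split $B_s(G,P)=B_s^{\rm res}G+B_s'G$, where
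\[
B_s^{\rm res}G(p)=\int\mathbf 1_\cR(s,q)\f{\rho\,\eta(l-k)}{d_s(q)}\,G(s,q)P(s,p-q)\,dq .
\]
The equation for $G$ is then
\begin{equation}\label{fixed}
G=G^{\rm L}+\cK G+\cE(G),
\end{equation}
with
\begin{align*}
\cK G&=\int_{t_0}^tS(t,s,p)B_s^{\rm res}G\,ds,\\
\cE(G)&=\int_{t_0}^tS(t,s,p)\big[B_s(P,P)+B_s(P,G)+B_s'G+B_s(G,G)\big]\,ds .
\end{align*}

\subsection{The majorant}
The growth which can still occur after time $t$ is measured by
\[
\Lambda(t,\xi)=|\xi|\int_t^T\log_+\Big(\f{bs^2}{\min(|\xi|,\xi_0)}\Big)\f{ds}{s^2},\qquad\Lambda(t,0)=0 .
\]

\begin{lem}\label{lem:Lambda}
For $t_0\le s\le t\le T$, the following hold.
\begin{itemize}
\item[(1)] $\Lambda(s,\xi)-\Lambda(t,\xi)\ge\int_{|\xi|/t}^{|\xi|/s}\log_+(b|\xi|/l^2)\,dl$, and $\Lambda(t_0,\xi_0)=\Lambda_0$.
\item[(2)] $\Lambda(t,\xi)\le\Lambda(t,\eta)+\Lambda(t,\xi-\eta)$.
\item[(3)] $|\Lambda(t,\xi)-\Lambda(t,\eta)|\le\delta$ whenever $|\xi-\eta|\le2k_1$.
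\end{itemize}
\end{lem}

\begin{proof}
The substitution $l=|\xi|/s$ proves (1). It also shows that $\Lambda(t,\xi)\le2(b|\xi|)^{1/2}$ for $|\xi|\le\xi_0$, so that (3) follows from (2).

The quotient $\Lambda/|\xi|$ is nonincreasing in $|\xi|$. For (2), it is therefore enough to check that $\Lambda$ is nondecreasing in $\xi>0$. This is clear for $\xi\ge\xi_0$. For $\xi<\xi_0$, put $s_\xi=(\xi/b)^{1/2}\le T/N$. Then
\[
\p_\xi\Lambda=\int_{\max(t,s_\xi)}^T\Big(2\log\f s{s_\xi}-1\Big)\f{ds}{s^2}.
\]
The integrand changes sign once, from negative to positive. Its integral over $[s_\xi,T]$ equals $s_\xi^{-1}-T^{-1}(2\log(T/s_\xi)+1)$, which is positive. Hence $\p_\xi\Lambda\ge0$.
\end{proof}

Next, let
\[
w(\xi)=\sum_{j\in\Z}\jb j^{-2}\jb{\delta(\xi-j\xi_0)}^{-2},\qquad
\zeta(p)=1+\f{|k|}{k_1}+\f{|\xi|}{\xi_0},\qquad
\mu(t)=2-\f{\log t}{\log T}.
\]
Then $w\lesssim1$, $w(0)\ge1$, $w(\xi_0)\ge\f12$ and $|w'|\le\delta w$. The inequality $\jb\cdot^{-2}*\jb\cdot^{-2}\lesssim\jb\cdot^{-2}$, on $\R$ and on $\Z$, gives $w*w\lesssim\delta^{-1}w$. Since $L$ is locally integrable and is bounded away from the origin, we also have
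\begin{equation}\label{ww}
(Lw)*w\lesssim\delta^{-1}w .
\end{equation}
The majorant is
\[
\Phi(t,p)=\alpha\jb k^{-2}w(\xi)\,e^{-\Lambda(t,\xi)-\mu(t)\zeta(p)}\lesssim\alpha .
\]
By Lemma \ref{lem:Lambda} and the subadditivity of $\zeta$,
\begin{align}
\Phi(t,q)\Phi(t,p-q)&\le\alpha\,\fm(k,l)\f{w(\eta)w(\xi-\eta)}{w(\xi)}\Phi(t,p),\label{P1}\\
\Phi(t,q)&\lesssim\Phi(t,p)\qquad\text{if }|k-l|\le2,\ |\xi-\eta|\le1.\label{P2}
\end{align}
Moreover, $\p_t\Phi\ge\zeta\Phi/(t\log T)$. So $\Phi$ increases in time, and
\begin{equation}\label{P3}
\int_{t_0}^t\f{\zeta(p)\Phi(s,p)}s\,ds\le N\Phi(t,p).
\end{equation}

We solve \eqref{fixed} in the Banach space of real Borel functions on $[t_0,T]\times\R^2$ with finite norm
\[
\|G\|_\Phi=\max\Big(\sup_{\cR}\f{|G|}\Phi,\ \sup_{\cR^c}\f{|G|}{\Gamma\Phi}\Big).
\]
On the support of $G_0$, Lemma \ref{lem:Lambda} gives $\Phi(t_0,p)\gtrsim\alpha N^{-6}e^{-\Lambda_0}$. Hence
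\begin{equation}\label{seed}
\|G^{\rm L}\|_\Phi\lesssim N^{-4},\qquad\text{and so}\qquad\|G^{\rm L}\|_\Phi\le\theta/4 .
\end{equation}

\subsection{Estimates of the resonant term}

\begin{lem}\label{lem:K}
We have $\|\cK G\|_\Phi\le(1-\f\theta2)\|G\|_\Phi$. If $G\ge0$ on $\cR$, then $\cK G\ge0$ on $\cR$.
\end{lem}

\begin{proof}
Let $\|G\|_\Phi\le1$. Only the values of $G$ on $\cR$ enter $\cK G$. By \eqref{k1}, \eqref{P2} and $|P|\lesssim b/\delta$, we have everywhere
\[
|\cK G|\lesssim Tb\delta^{-1}\Phi\lesssim N^9\Phi .
\]
This proves the required bound on $\cR^c$.

Now let $(t,p)\in\cR$. By symmetry, we may assume $\xi\ge0$, so that $k\ge-\delta$. Consider a point $(s,q)$ at which the integrand is not zero. Since $|\eta-\xi|\le1$ and $1/s\le\delta$, we have $|l-\xi/s|\le2\delta$. As $\xi/s\ge\xi/t\ge k-\delta$, it follows that $l\ge k-3\delta$. Thus only one bump of $P$ contributes, and
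\[
|l-k-1|\le\delta,\qquad l\ge\max(|k|,1-2\delta),\qquad\eta\ge\f{t_0}2,\qquad\Big|\f\xi s-\f\xi t-1\Big|\le4\delta .
\]
In particular, $\eta(l-k)>0$, which proves the positivity.

By Lemma \ref{lem:Lambda}(1) and $\log_+(bs^2/\xi)\le2N$,
\[
\Lambda(s,\xi)-\Lambda(t,\xi)\ge(1-4\delta)\log_+\f{bs^2}\xi\ge\log\f{b\eta}{l^2}-C\delta N .
\]
Here we used $\xi/s=l(1+O(\delta))$ and $\xi=\eta(1+O(\delta))$. For the other factors of $\Phi$, we have
\begin{gather*}
\jb l\ge\jb k,\qquad w(\eta)\le e^\delta w(\xi),\qquad\Lambda(s,\eta)\ge\Lambda(s,\xi)-\delta,\\
\mu(s)\zeta(q)\ge\mu(t)\zeta(p)-2/\xi_0 .
\end{gather*}
Therefore
\[
\Phi(s,q)\le(1+CN^{-4})\f{l^2}{b\eta}\Phi(t,p).
\]
We use $S\le1$ and integrate first in $s$, by means of
\begin{equation}\label{Orr}
\int_\R\f{\rho\,ds}{d_s(q)}=\f\pi{l^2}.
\end{equation}
Integrating next over the bump, we find
\[
|\cK G(t,p)|\le(1+CN^{-4})(1-\theta)\Phi(t,p)\le(1-\tfrac\theta2)\Phi(t,p).\qedhere
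\]
\end{proof}

We now show that this bound is nearly attained along the chain. For integers $k_2\le j\le k_1$, define
\[
\Omega_j=\{|k-j|\le j\delta,\ |\xi-\xi_0|\le j\},\qquad\cR_j=\{(t,p)\in\cR:\ p\in\Omega_j\}.
\]

\begin{lem}\label{lem:chain}
On $\cR_{k_2}$, we have $\cK^{k_1-k_2}G^{\rm L}\gtrsim\alpha N^{-13}$.
\end{lem}

\begin{proof}
If $p\in\Omega_j$, then any $t>0$ with $|\xi-kt|\le\delta t$ satisfies $t\ge n/(2N^2)$ and
\begin{equation}\label{times}
|\xi_0/t-j|\le3j\delta\le3N^{-2}.
\end{equation}
In particular, all such times belong to $[t_0,T]$. On $\cR_{k_1}$, we have $G_0=\gamma$ and, by \eqref{par},
\[
n^{-3}\int_{t_0}^td_\tau(p)\,d\tau\lesssim n^{-3}\xi_0^3/k_1=1 .
\]
Hence $G^{\rm L}\gtrsim\gamma$ on $\cR_{k_1}$.

Let $k_2\le j<k_1$, and suppose that $G\ge0$ on $\cR$ and $G\ge a\ge0$ on $\cR_{j+1}$. Take $(t,p)\in\cR_j$. Every $q$ with $|l-k-1|\le\delta$ and $|\eta-\xi|\le1$ lies in $\Omega_{j+1}$. By \eqref{times}, all the resonant times of $q$ lie in $[t_0,t]$. They include the interval $|s-\eta/l|\le\delta\eta/(2l^2)$, whose half-length exceeds $N^3$. This interval carries at least the fraction $1-\theta$ of the integral \eqref{Orr}.

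For such $s$ and for $\tau\in[s,t]$, we have $|\xi/\tau-k|\le2$, and so $d_\tau(p)\lesssim T^2$. The same bound on $d_\tau$ holds on the support of $P_0$ for all $\tau\le T$. By \eqref{par}, both viscous factors $S(t,s,p)$ and $S(s,t_0,p-q)$ are at least $1-C\theta$. Finally,
\[
\f{b\,\eta(l-k)}{l^2}\ge(1-C\delta)\f{k_1^2}{(j+1)^2}.
\]
We conclude that $\cK G\ge(1-C\theta)k_1^2(j+1)^{-2}a$ on $\cR_j$.

Since $(1-C\theta)^{k_1}\gtrsim1$, induction gives
\[
\cK^{k_1-k_2}G^{\rm L}\gtrsim\gamma\Pi\quad\text{on }\cR_{k_2},\qquad\Pi=\prod_{i=k_2+1}^{k_1}\f{k_1^2}{i^2}.
\]
Comparing the integral $\Lambda_0$ with a sum, we have
\[
\Lambda_0\le\log(2N)+\sum_{i=k_2}^{k_1-1}\log\f{k_1^2}{i^2}=\log(2N^3\Pi).
\]
Thus $\gamma\Pi\ge\f12\alpha N^{-13}$.
\end{proof}

\subsection{Estimates of the remainder}

\begin{lem}\label{lem:E}
If $\|G\|_\Phi\le1$ and $\|H\|_\Phi\le1$, then
\[
\|\cE(G)\|_\Phi\le N^{-20},\qquad\|\cE(G)-\cE(H)\|_\Phi\le N^{-20}\|G-H\|_\Phi .
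\]
\end{lem}

\begin{proof}
We bound each term by a multiple of $\zeta\Phi/s$, using $|G|,|H|\le\Gamma\Phi$, $\|P\|_{L^1}\lesssim b$, $|P|\lesssim b/\delta$ and $n\ge N^{100}$.

\begin{itemize}
\item The source term.
\end{itemize}
On the support of $P$, we have $d_s\gtrsim s^2$. The function $B_s(P,P)$ is supported in $\{|k|\le3,\ |\xi|\le2\}$, where $\Phi\gtrsim\alpha$. Hence
\[
|B_s(P,P)|\lesssim\f{b^2}{\delta\alpha t_0}\f\Phi s=\f{N^{15}}n\f\Phi s .
\]

\begin{itemize}
\item The transport term.
\end{itemize}
For $q$ in the support of $P$, we have $|l\xi-\eta k|\lesssim\xi_0\zeta(p)$. By \eqref{P2},
\[
|B_s(P,G)|\lesssim\f{b\xi_0\Gamma}{s^2}\zeta\Phi\le N^{-34}\f{\zeta\Phi}s .
\]

\begin{itemize}
\item The rest of the reaction term.
\end{itemize}
The term $B_s'G$ has two parts. The first has numerator $|\eta(l-k)|\lesssim\xi_0\zeta(p)$ and is restricted to $\cR^c$, where $d_s\ge\delta^2s^2$. The second has numerator $|l(\xi-\eta)|\le|l|$. We estimate it by \eqref{k2}, noting that $\fm\gtrsim1$ for $|k-l|\le2$ and that $\int_{|\eta-\xi|\le1}L(\eta)\,d\eta\lesssim1$. With \eqref{P2}, this gives
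\[
|B_s'G|\lesssim\f{b\xi_0\Gamma}{\delta^2s^2}\zeta\Phi+\f{b\Gamma}{\delta}\f\Phi s\lesssim N^{-24}\f{\zeta\Phi}s .
\]

\begin{itemize}
\item The nonlinear term.
\end{itemize}
We use $|l\xi-\eta k|\le|l||\xi|+|\eta||k|$, together with \eqref{P1}, Lemma \ref{lem:kernel} and \eqref{ww}, to obtain
\[
|B_s(G,H)|\lesssim\f{\alpha\Gamma^2}\delta\Big(\f{|\xi|}s+|k|\Big)\Phi
\lesssim\f{\alpha\Gamma^2}\delta(\xi_0+k_1T)\f{\zeta\Phi}s\lesssim N^{-23}\f{\zeta\Phi}s .
\]

Adding these bounds and applying \eqref{P3}, we get $|\cE(G)|\lesssim N^{-22}\Phi$. The terms containing $G$ are linear or bilinear, so the same bounds give the estimate for the difference.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By \eqref{seed} and Lemmas \ref{lem:K} and \ref{lem:E}, the right side of \eqref{fixed} is a contraction of the unit ball of $\|\cdot\|_\Phi$. Let $G$ be its fixed point. Then $F=P+G$ decays exponentially in $p$, so \eqref{ansatz} defines the unique solution of \eqref{NS} for $t\le T$. We have
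\[
G=\sum_{i\ge0}\cK^iG^{\rm L}+(1-\cK)^{-1}\cE(G),\qquad\|(1-\cK)^{-1}\cE(G)\|_\Phi\le2N^{-17}.
\]
Every term of the series is nonnegative on $\cR$. By Lemma \ref{lem:chain}, on $\cR_{k_2}$,
\[
G\ge\cK^{k_1-k_2}G^{\rm L}-C\alpha N^{-17}\gtrsim\alpha N^{-13}=N^{-63}/n .
\]

At the time $t=\xi_0/k_2=n/N$, the rectangle $\{|k-k_2|\le\delta/2,\ |\xi-\xi_0|\le1\}$ lies in $\cR_{k_2}$, and $P$ vanishes on it. The $L^2$ norm of $F$ on this rectangle is therefore at least $N^{-66}/n$. The change of variables \eqref{ansatz} multiplies horizontal frequencies by $\rho$ and $L^r$ norms by $\rho^{1-1/r}$. Since $\rho^{1/2}/n=\rho^{1/6}\nu^{1/3}$, we obtain \eqref{survive} with
\[
t_*=\rho^{-1}(n/N-t_0)\ge n/(2N\rho).
\]

It remains to prove \eqref{size}. We have $\jb D^m\ifD^\sigma\omega_\ini=\rho\,h(\rho x-t_0y,y)$, where
\[
\hat h=\jb{(\rho k,\xi-kt_0)}^m\jb{\tfrac1{\rho k}}^\sigma(P_0+G_0).
\]
We use $\|h\|_{L^1\cap L^2}\lesssim\|\hat h\|_{H^2}$ and the fact that $|k|\ge\f12$ on the support. The contribution of $P_0$ is at most $C_{m,\sigma}N^{C_m}\rho^{-\sigma}/n$. The contribution of $G_0$ obeys the same bound with the extra factor $\xi_0^me^{-\Lambda_0}\le e^{2mN-N^3/2}\le C_m$. As $1/n=\rho^{-1/3}\nu^{1/3}$, this gives \eqref{size}.
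\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $N=\lceil|\log\nu|^6\rceil$. We take $\rho=N^{-3}$ for \eqref{dataA}, and $\rho=\nu N^{300}$ for \eqref{dataB}. These choices give $n=\nu^{-1/3}/N$ and $n=N^{100}$ respectively. For small $\nu$, Proposition \ref{prop:main} applies in both cases, and \eqref{size} yields the required bound on the data.

In both cases, $2\rho N^2\le1$. On the frequency band in \eqref{survive}, we therefore have $\lambda(k)=|k|^{2/3}$ and
\[
\nu^{\f13}\lambda(k)t_*\ge\tfrac14N^{\f13}\ge\tfrac14|\log\nu|^2 .
\]
Since $N^{-66}\rho^{1/6}\nu^{1/3}\ge\nu$ for small $\nu$, the estimate \eqref{failure} follows from \eqref{survive}.\qed

\begin{thebibliography}{99}

\bibitem{AB} R.~Arbon and J.~Bedrossian, \emph{Quantitative hydrodynamic stability for Couette flow on unbounded domains with Navier boundary conditions}, arXiv:2404.02412.

\bibitem{B} J.~Bedrossian, \emph{Nonlinear echoes and Landau damping with insufficient regularity}, Tunis. J. Math. 3 (2021), 121--205.

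\bibitem{BGM} J.~Bedrossian, P.~Germain and N.~Masmoudi, \emph{On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017), 541--608.

\bibitem{BM} J.~Bedrossian and N.~Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015), 195--300.

\bibitem{BMM} J.~Bedrossian, N.~Masmoudi and C.~Mouhot, \emph{Landau damping in finite regularity for unconfined systems with screened interactions}, Comm. Pure Appl. Math. 71 (2018), 537--576.

\bibitem{BMV} J.~Bedrossian, N.~Masmoudi and V.~Vicol, \emph{Enhanced dissipation and inviscid damping in the inviscid limit of the Navier--Stokes equations near the two dimensional Couette flow}, Arch. Ration. Mech. Anal. 219 (2016), 1087--1159.

\bibitem{CLM} Q.~Chen, Z.~Li and C.~Miao, \emph{The optimal transition threshold for the 2D Couette flow in the infinite channel}, arXiv:2510.18365.

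\bibitem{DM} Y.~Deng and N.~Masmoudi, \emph{Long-time instability of the Couette flow in low Gevrey spaces}, Comm. Pure Appl. Math. 76 (2023), 2804--2887.

\bibitem{DZ} Y.~Deng and C.~Zillinger, \emph{Echo chains as a linear mechanism: norm inflation, modified exponents and asymptotics}, Arch. Ration. Mech. Anal. 242 (2021), 643--700.

\bibitem{FT} C.~Foias and R.~Temam, \emph{Gevrey class regularity for the solutions of the Navier--Stokes equations}, J. Funct. Anal. 87 (1989), 359--369.

\bibitem{GL} D.~Guo and X.~Luo, \emph{Inviscid damping without derivatives near Couette flow}, arXiv:2608.24840.

\bibitem{LS} Y.~Le Jan and A.-S.~Sznitman, \emph{Stochastic cascades and 3-dimensional Navier--Stokes equations}, Probab. Theory Related Fields 109 (1997), 343--366.

\bibitem{LLZ} H.~Li, N.~Liu and W.~Zhao, \emph{Stability threshold of the two-dimensional Couette flow in the whole plane}, J. Funct. Anal. 290 (2026), 111271; arXiv:2501.10818.

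\bibitem{LMZ} H.~Li, N.~Masmoudi and W.~Zhao, \emph{A dynamical approach to the study of instability near Couette flow}, Comm. Pure Appl. Math. 77 (2024), 2863--2946.

\bibitem{MZ} N.~Masmoudi and W.~Zhao, \emph{Stability threshold of two-dimensional Couette flow in Sobolev spaces}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022), 245--325.

\bibitem{WZ} D.~Wei and Z.~Zhang, \emph{Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow}, Tunis. J. Math. 5 (2023), 573--592.

\end{thebibliography}

\end{document}
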